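\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rmq}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\wn}[1]{\left|#1\right|_{\mathrm w}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On the asymptotic efficiency of higher-order Stochastic Newton algorithms in nearly linear dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Stochastic Newton algorithms are asymptotically efficient when the dimension $d$ is fixed. When $d$ grows with the sample size $n$, even the batch estimator can lose this property at $d\asymp\sqrt n$. We construct a higher-order stochastic Newton algorithm that reads the data once, evaluates one gradient per observation, and stays efficient for every linear functional of the parameter far beyond this point. If the gradient of the risk is H\"older of order $s>1$, the algorithm is efficient when $d=o(n^{1-1/s})$, and otherwise no estimator is efficient over the class. If the risk is Gevrey, it is enough that $n/d$ exceeds a power of $\log n$, and some such power is necessary. The loss itself need not be smooth. In particular, logistic, softmax and quantile regressions admit efficient one-pass estimators as soon as $d\log^{12}n=o(n)$. This holds for sub-Gaussian designs of unknown law and arbitrary covariance, without sparsity, and under misspecification.
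\end{abstract}

\section{Introduction}

Stochastic approximation estimates the minimizer $\theta\in\R^d$ of a risk $G(h)=\E[g(X,h)]$ from a stream $X_1,\dots,X_n$ of independent copies of $X$. Its central guarantee is asymptotic efficiency. Averaged gradient algorithms \cite{PJ}, and the stochastic Newton algorithms of Boyer and Godichon-Baggioni \cite{BGB}, satisfy
\begin{equation}\label{clt}
\sqrt n\,(\theta_n-\theta)\xrightarrow[n\to+\infty]{\mathcal L}\mathcal N\left(0,H^{-1}\Sigma H^{-1}\right),
\end{equation}
where $H$ is the Hessian of $G$ and $\Sigma$ the covariance of the stochastic gradient, both at $\theta$. This limit justifies confidence intervals for a coefficient or for a prediction.

It is proved for fixed $d$, whereas the applications are high-dimensional: the softmax experiment of \cite{BGB} has $7840$ parameters and $60000$ observations. The obstacle in growing dimension is bias. The estimation error has norm of order $\sqrt{d/n}$. The nonlinearity of $\nabla G$ squares it, and the resulting bias of order $d/n$ may lie in a single direction. It is negligible in norm, but it exceeds the standard deviation $n^{-1/2}$ of a coordinate once $d\gg\sqrt n$. The batch estimator has the same defect (Remark \ref{rbatch}).

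We determine how fast $d$ may grow if \eqref{clt} is to hold in every direction, and we show that one pass over the data reaches this limit.

\subsection{Related works}

The study of M-estimators in growing dimension goes back to Huber \cite{Hub}. For general nonlinear problems, the classical conditions for normality are at best $d^2=o(n)$, and they are stronger for nonsmooth losses \cite{Por,HS}. Cattaneo, Jansson and Ma \cite{CJM} use the jackknife to treat two-step estimators with $d\asymp\sqrt n$. Lin, Su, Mou, Ding and Wainwright \cite{Lin} show that the jackknife moves the barrier from $n\asymp d^2$ to about $d^{3/2}$ for a class of Z-estimators that includes generalized linear models. This is the closest result to ours.

More is known under additional structure, such as linear models with errors independent of the design \cite{Mam}, or logistic regression with a Gaussian design \cite{SC}. When the estimating equation is linear in the parameter, nearly linear dimension has already been reached \cite{LMNR,ABG,CK}, in \cite{LMNR,CK} with fewer logarithmic factors than here.

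A second line of work estimates a \emph{known} smooth function of a mean-like parameter \cite{INK,Nem,KZ,KL}. The threshold $d=o(n^{1-1/s})$ comes from there. These results start from an estimate that is already $\sqrt n$-consistent in every direction, which is precisely what is missing for M-estimation. Higher-order influence functions \cite{LMNR} and higher-order orthogonal moments \cite{MSZ,BJW} remove bias in a related way.

For online algorithms, finite-sample analyses such as \cite{JKKNS,JP} control the excess risk or the norm of the error, so they do not detect the bias above. Extrapolation over step sizes reduces the bias of stochastic gradient descent in fixed dimension \cite{DDB}.

\subsection{Contributions}

We define a higher-order stochastic Newton algorithm (HSNA) and prove the following.
\begin{itemize}
\item If $\nabla G$ is H\"older of order $s>1$, efficient estimators exist if and only if $d=o(n^{1-1/s})$, and the HSNA is then one of them (Theorem \ref{teff} and Corollary \ref{ciff}). A Lipschitz Hessian, as in \cite{BGB}, is the case $s=2$.
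\item If $\nabla G$ is Gevrey with index $\alpha$, the HSNA is efficient when $d\log^{2\alpha+11}n=o(n)$. When $d\ge n/\log^{2a}n$ with $a<\alpha$, no estimator has a polynomial rate.
\item Logistic, softmax and quantile regressions are covered with $\alpha=1/2$ (Theorem \ref{tapp}). We know of no earlier estimator, online or batch, shown to be efficient in nearly linear dimension for these problems with a general design.
\end{itemize}

Several ingredients are borrowed. The inversion series is classical \cite{Sch}. Feeding independent estimates to a Taylor expansion, and following a weak and a strong norm together, is the method of \cite{Nem,KL}. The differentiation kernel is that of \cite{PT}, the linear solver is a variant of those of \cite{ABH,CLZ}, and the lower bound adapts the construction of \cite{Nem,KZ}.

The difficulty specific to our problem is that the function to be inverted is unknown. Its $j$-th derivative has $d^{j+1}$ entries, while only about $d$ observations are available. We never estimate these tensors. We estimate their action on a few vectors, indexed by intervals so that the required independence costs only quadratically many blocks of data.

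\subsection{Organization of the paper}

Section \ref{sframe} lists the assumptions. Section \ref{salgo} describes the algorithm and its guarantees, Section \ref{slow} contains the lower bounds, and Section \ref{sapp} treats regression models. Proofs are collected in Appendix \ref{sproofs}.

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm and $\B(c,r)$ for a closed ball. For a multilinear map $T$, $\|T\|_{op}$ is the supremum of $\|T[u_1,\dots,u_j]\|$ over unit vectors. The strong and weak norms of a random vector $V\in\R^d$ are
\[
\|V\|_2=\left(\E\|V\|^2\right)^{1/2},\qquad \wn{V}=\sup_{\|v\|=1}\left(\E\ip vV^2\right)^{1/2},
\]
so that $\wn V\le\|V\|_2\le\sqrt d\,\wn V$.

\section{Framework}\label{sframe}

Let $\psi(x,h)\in\R^d$ be a measurable gradient or subgradient of $g(x,\cdot)$, and let $F(h)=\E[\psi(X,h)]$, with $F(\theta)=0$. The gradient structure is not needed for Theorems \ref{tfin} and \ref{teff}, where $\psi$ may be any estimating function. Put
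\[
H=DF(\theta),\qquad\Sigma=\mathrm{Cov}\,\psi(X,\theta),\qquad\bar\psi_n=\frac1n\sum_{i=1}^n\psi(X_i,\theta),\qquad F_j=\frac{D^jF}{j!}.
\]
The dimension, the function $\psi$ and the law of $X$ may depend on $n$. We fix a constant $A\ge4$ and set $\rho=1-1/A$.

\begin{itemize}
\item[\textbf{(A1)}] A closed convex set $\Theta\supset\B(\theta,1)$ and a point $h_{\rm init}\in\Theta$ with $\|h_{\rm init}-\theta\|\le n^A$ are known. The map $F$ is continuously differentiable, and $\|I_d-DF(h)\|_{op}\le\rho$ on $\Theta$.
\item[\textbf{(A2)}] For $h\in\Theta$, $\mathrm{Cov}\,\psi(X,h)\preceq AI_d$. For $h\in\B(\theta,1)$,
\[
\wn{\psi(X,h)-\psi(X,\theta)}\le A\|h-\theta\|^{1/2}.
\]
\end{itemize}
The contraction in (A1) holds if $A^{-1}I_d\preceq\nabla^2G\preceq I_d$. In regression, a preliminary whitening brings us to this case whatever the covariance of the design. We also assume one of two smoothness conditions on $\B(\theta,1)$.
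\begin{itemize}
\item[\textbf{(A3a)}] (H\"older) For some $s>1$ and $M\ge1$, with $K=\lceil s\rceil-1$,
\[
\|F_j(h)\|_{op}\le M^{j-1}\quad(2\le j\le K),\qquad\|F_K(h)-F_K(h')\|_{op}\le M^{s-1}\|h-h'\|^{s-K}.
\]
\item[\textbf{(A3b)}] (Gevrey) For some $\alpha\ge0$ and all $j\ge2$, $\|F_j(h)\|_{op}\le(Aj^\alpha)^{j-1}$.
\end{itemize}
Both concern the mean $F$ only. Since $s\le2^{s-1}$, (A3b) implies (A3a) for every integer $s\ge2$, with $M=2As^\alpha$.

We call estimators $\hat\theta_n$ \emph{efficient} over a class of problems if, for every $\epsilon>0$,
\begin{equation}\label{eff}
\sup_{\|v\|=1}\PP\left(\sqrt n\,\big|\ip v{\hat\theta_n-\theta+H^{-1}\bar\psi_n}\big|>\epsilon\right)\xrightarrow[n\to+\infty]{}0
\end{equation}
uniformly over the class. This is the linear expansion behind \eqref{clt}, required in each direction. The estimator does not depend on $v$.

\section{The higher-order stochastic Newton algorithm}\label{salgo}

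\subsection{Implementation of the HSNA}

Let $\theta_0$ be close to $\theta$ and $H_0=DF(\theta_0)$. Formal inversion of the Taylor series of $F$ gives $\theta=\theta_0+\sum_{k\ge1}\Delta_k$, where $\Delta_k=-H_0^{-1}R_k$ and
\begin{equation}\label{series}
R_1=F(\theta_0),\qquad R_k=\sum_{j=2}^k\ \sum_{k_1+\dots+k_j=k}F_j(\theta_0)[\Delta_{k_1},\dots,\Delta_{k_j}]\quad(k\ge2).
\end{equation}
The $k_i$ are positive integers, and $\Delta_1$ is the Newton step. The algorithm estimates $\Delta_1,\dots,\Delta_K$. Its parameters are the order $K$, a block size $m$ and a radius $r$. We set
\[
L=\lceil A(A+1)\log n\rceil,\qquad m_i=\lceil m/i^2\rceil\quad(1\le i\le L),\qquad\lambda=2K^{5/2}/r.
\]
Every evaluation of $\psi$ below uses a new observation and new auxiliary randomness.

\subsubsection{Construction of the derivative estimates}

Let $U$ be uniform on $[-1,1]$, let $P_l$ be the Legendre polynomials, and define $\kappa=\sum_{l=1}^K(2l+1)P_l'(0)P_l$. By orthogonality, and since $P_l'(0)^2=l^2P_{l-1}(0)^2\le l$,
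\begin{equation}\label{kernel}
\E[\kappa(U)U^a]=\mathbf 1_{a=1}\quad(0\le a\le K),\qquad\E[\kappa(U)^2]\le3K^3.
\end{equation}
For $1\le j\le K$ and vectors $w_1,\dots,w_j$, a \emph{probe} of radius $r$ is the random vector
\[
Q_r(w_1,\dots,w_j)=\frac1{j!}\left(\prod_{l=1}^j\frac{K\|w_l\|\,\kappa(U_l)}r\right)\psi\left(X,\ \theta_0+\frac rK\sum_{l=1}^jU_l\frac{w_l}{\|w_l\|}\right),
\]
where the $U_l$ are independent copies of $U$. It is zero if some $w_l$ is zero. Its mean is close to $F_j(\theta_0)[w_1,\dots,w_j]$.

Probes also give an estimate $\Sol(w)$ of $H_0^{-1}w$. Start from $x=0$, and for $i=L,L-1,\dots,1$ perform
\[
x\leftarrow x+w-\left(\text{average of $m_i$ probes }Q_{ir}(x)\right).
\]
Then $\Sol(w)$ is the final value of $x$.

\subsubsection{The algorithm}

\begin{enumerate}
\item \emph{Pilot.} Start from $h=h_{\rm init}$. For $i=L,\dots,1$, subtract from $h$ the average of $m_i$ values $\psi(X,h)$ and project onto $\Theta$. Call the result $\theta_0$.

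\item \emph{Corrections.} Go through the integer intervals $I\subset\{1,\dots,K\}$ by increasing length, and compute $\hat\Delta_I=-\Sol(\hat R_I)$, with $\hat R_I$ defined as follows.

If $|I|=1$, it is the average of $m$ values $\psi(X,\theta_0)$.

If $|I|\ge2$, let $\pi=(I_1,\dots,I_j)$ range over the partitions of $I$ into $j\ge2$ consecutive intervals. Set
\[
W_\pi=\prod_{l=1}^j\lambda\|\hat\Delta_{I_l}\|,\qquad W_I=\sum_\pi W_\pi.
\]
Draw $\pi$ with probability $W_\pi/W_I$ and form $(W_I/W_\pi)\,Q_r(\hat\Delta_{I_1},\dots,\hat\Delta_{I_j})$. Then $\hat R_I$ is the average of $m$ independent repetitions. It is zero if $W_I=0$.

\item \emph{Newton step.} Let $\hat F$ be the average of $\psi(X,\theta_0)$ over all the remaining observations, except those needed for one more call to $\Sol$. Return
\[
\hat\theta_n=\theta_0-\Sol(\hat F)+\sum_{k=2}^K\hat\Delta_{\{1,\dots,k\}}.
\]
\end{enumerate}

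The vector $\hat\Delta_I$ estimates $\Delta_{|I|}$. Given $\theta_0$, it depends only on the blocks of data assigned to subintervals of $I$. The arguments of each probe are therefore independent, and no noise term is ever multiplied by itself.

The algorithm stores $O(K^2d)$ numbers. Each observation costs one evaluation of $\psi$ and $O(Kd+K^2)$ operations, since a partition is a path through the cut points of $I$ and can be drawn by dynamic programming. If $m\ge L$, then $\sum_im_i\le3m$, so all but at most $10K^2m$ observations go into $\hat F$.

\subsection{Convergence results for the HSNA}

We begin with a finite-sample bound. Set
\[
\beta=M^{s-1}r^s,\qquad\bar\beta=\beta\sum_{i=1}^L\rho^{i-1}i^{s-1}.
\]

\begin{theo}\label{tfin}
There are constants $c_0,C>0$, depending only on $A$, with the following property. Assume (A1), (A2) and (A3a), take $K=\lceil s\rceil-1$, and let $m$, $r$ and $\delta$ satisfy
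\begin{equation}\label{cond}
L\le m\le\frac n{20K^2},\qquad MrL\le\frac12,\qquad\max\left\{\sqrt{d/m},\ \beta L^{s-1}\right\}\le\delta\le\frac{c_0}\lambda.
\end{equation}
Then the event $E=\{\|\theta_0-\theta\|\le\delta\}$ has probability at least $1-Cd/(m\delta^2)$, and
\[
\sqrt n\,\wn{\big(\hat\theta_n-\theta+H^{-1}\bar\psi_n\big)\mathbf 1_E}\le C\left(\lambda\delta\sqrt{\frac nm}+\sqrt n\,\bar\beta+K\sqrt{\frac mn}+\sqrt\delta+(M\delta)^{\min\{1,s-1\}}\right).
\]
\end{theo}

See Appendix \ref{pfin} for the proof. The constants depend neither on $d$ nor on $s$, so the order may grow with $n$. This yields the main result, proved in Appendix \ref{peff}.

\begin{theo}\label{teff}
Assume (A1) and (A2). The HSNA is efficient in the sense of \eqref{eff} in both of the following cases.
\begin{itemize}
\item[(i)] Assumption (A3a) holds with fixed $s$ and $M$, and $d=o(n^{1-1/s})$. One takes
\[
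K=\lceil s\rceil-1,\quad m=\lceil n/t^2\rceil,\quad r=t^3\sqrt{d/m},\quad t=\min\big\{\log n,\,(n^{1-1/s}/d)^{1/16}\big\}.
\]
\item[(ii)] Assumption (A3b) holds with fixed $\alpha$, and $d\log^{2\alpha+11}n=o(n)$. One takes
\[
K=\lceil\log n\rceil,\quad m=\left\lceil\frac n{(Kt)^2}\right\rceil,\quad r=\frac1{6A(K+1)^\alpha L},\quad t=\left(\frac n{d\log^{2\alpha+11}n}\right)^{1/8}.
\]
\end{itemize}
\end{theo}

Confidence intervals follow. Given a unit vector $v$, use at most $4m=o(n)$ further observations to compute $\hat w=\Sol(v)$, and then the average $\hat s_v^2$ of $m$ values $\ip{\hat w}{\psi(X,\theta_0)}^2$.

\begin{cor}\label{cci}
In either case of Theorem \ref{teff}, suppose that $F=\nabla G$, that the smallest eigenvalue of $\Sigma$ is bounded away from zero, and that $\sup_{\|u\|=1}\E|\ip u{\psi(X,\theta)}|^3$ is bounded. For every sequence of unit vectors $v=v_n$, with $s_v^2=v^TH^{-1}\Sigma H^{-1}v$,
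\[
\frac{\sqrt n\,\ip v{\hat\theta_n-\theta}}{s_v}\xrightarrow[n\to+\infty]{\mathcal L}\mathcal N(0,1)\qquad\text{and}\qquad\frac{\hat s_v}{s_v}\xrightarrow[n\to+\infty]{\PP}1.
\]
\end{cor}

\section{Optimality of the conditions on the dimension}\label{slow}

The next bound applies to all estimators. They may know the loss, store the data and be randomized.

\begin{theo}\label{tlow}
Let $d\ge5$, $n\ge2$ and $x=\min\{1,d/n\}$. Define
\[
\varepsilon=c\,x^{s/2}\quad\text{for (A3a)},\qquad\varepsilon=c\exp\big(-Cx^{-1/(2a)}\big)\quad\text{for (A3b)},
\]
where $0<a<\alpha$ is arbitrary and $c,C>0$ are suitable constants depending only on $s$, or on $a$ and $\alpha$. There are a convex loss and a finite family of laws for $X$, satisfying (A1), (A2) and the chosen smoothness condition, such that for every estimator $T$ some law in the family gives
\[
\PP\left(|T-\ip{e_1}\theta|\ge\varepsilon\right)\ge1/4.
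\]
\end{theo}

\begin{cor}\label{ciff}
Over the class defined by (A1), (A2) and (A3a), efficient estimators exist if and only if $d=o(n^{1-1/s})$. Over the class defined by (A1), (A2) and (A3b), if $d\ge n/\log^{2a}n$ for some $0<a<\alpha$, then no estimator of $\ip{e_1}\theta$ converges uniformly at a rate $n^{-b}$ with $b>0$.
\end{cor}

Both statements are proved in Appendix \ref{plow}.

\begin{rmq}[The batch estimator stops at $\sqrt n$]\label{rbatch}
Write $h=(h_1,h')$, take $X\sim\mathcal N(0,I_d)$, and let
\[
g(x,h)=\tfrac14\|h\|^2+\tfrac1{16}h_1\|h'\|^2-\ip xh\qquad\text{on }\Theta=\B(0,1).
\]
Then $\theta=0$, $H=I_d/2$, and (A1), (A2) and (A3b) hold with $\alpha=0$. If $d\to\infty$ and $d/n\to0$, the empirical risk minimizer tends to zero. With probability tending to one it solves $h_1/2+\|h'\|^2/16=\bar X_1$ and $(1/2+h_1/8)h'=\bar X'$, where $\bar X=(\bar X_1,\bar X')$ is the sample mean. Hence
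\[
h_1=2\bar X_1-\left(\tfrac12+o_{\PP}(1)\right)d/n.
\]
It is thus not efficient unless $d^2=o(n)$, whereas the HSNA is efficient for $d\log^{11}n=o(n)$.
\end{rmq}

\section{Applications}\label{sapp}

Let $X=(Z,Y)$ with $Z\in\R^p$, and suppose that $S=\E[ZZ^T]$ is invertible. The target $\theta$ is the minimizer of the risk, and the model need not be correct. For a known constant $B\ge1$, we assume a sub-Gaussian design and a bounded signal strength:
\begin{equation}\label{design}
\left(\E|\ip uZ|^k\right)^{1/k}\le B\sqrt{k\,u^TSu}\quad(u\in\R^p,\ k\ge2),\qquad\theta^TS\theta\le B^2.
\end{equation}
These conditions are invariant under linear changes of the covariates.

\paragraph{Least-square regression.} Here $g=\frac12(Y-\ip hZ)^2$, and we assume $\E[Y^4]\le B$.

\paragraph{Logistic and softmax regressions.} The label $Y$ lies in $\{0,\dots,J\}$ with $J$ fixed, and its conditional law is arbitrary. With $h=(h_1,\dots,h_J)\in\R^{pJ}$ and $h_0=0$,
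\[
g=\log\Big(1+\sum_{k=1}^Je^{\ip{h_k}Z}\Big)-\ip{h_Y}Z.
\]
The matrix $S$ acts on each block of the parameter. Logistic regression is the case $J=1$.

\paragraph{Quantile regression.} At level $\tau\in(0,1)$, $\psi=(\mathbf 1_{Y\le\ip hZ}-\tau)Z$. We assume that $Y-\ip\theta Z$ has a conditional density satisfying
\[
f(y\mid Z)\ge f_0(y),\qquad|\partial_y^jf(y\mid Z)|\le B^{j+1}j!\quad(j\ge0),
\]
for a fixed positive continuous function $f_0$. Gaussian, Student and Cauchy errors are allowed.

\medskip

In each case, let $\hat S$ be the average of $ZZ^T$ over the first $\lceil\sqrt{np}\rceil$ observations. Run the HSNA of Theorem \ref{teff}(ii), with $\alpha=1/2$, on the other observations. Use the covariates $(2\hat S)^{-1/2}Z$, the loss $g/B$, the set $\Theta=\B(0,2B+1)$ and $h_{\rm init}=0$. Finally, return to the original coordinates. The whitening costs $O(d^2)$ operations per observation, like the Riccati update of \cite{BGB}.

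\begin{theo}\label{tapp}
In each of these models, assume \eqref{design} and $d\log^{12}n=o(n)$, and take $A$ large enough in terms of $B$, $J$ and $f_0$. For every sequence $v=v_n$ with $v^TS^{-1}v=1$,
\[
\sqrt n\,\ip v{\hat\theta_n-\theta+H^{-1}\bar\psi_n}\xrightarrow[n\to+\infty]{\PP}0.
\]
If moreover $\Sigma\succeq cS$ for a constant $c>0$, then
\[
\frac{\sqrt n\,\ip v{\hat\theta_n-\theta}}{\sqrt{v^TH^{-1}\Sigma H^{-1}v}}\xrightarrow[n\to+\infty]{\mathcal L}\mathcal N(0,1).
\]
In well-specified logistic and softmax models this last condition always holds, and the variance is the Cram\'er--Rao bound $v^TH^{-1}v$.
\end{theo}

The assumptions of Theorem \ref{teff} are checked in Appendix \ref{papp}.

\section{Conclusion}

The largest dimension compatible with efficiency is governed by the smoothness of the risk. One pass over the data reaches it exactly in H\"older classes, and up to a power of $\log n$ in Gevrey classes.

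These results are theoretical. The algorithm uses the horizon and the constants of the class, and we make no claim about its performance at practical sample sizes. The best exponent of $\log n$ lies between $2\alpha$ and $2\alpha+11$, and we have not determined it. Our lower bound concerns the whole Gevrey class, so it leaves open whether $d=o(n)$ suffices for logistic regression itself.

\appendix
\section{Proofs}\label{sproofs}

\subsection{Proof of Theorem \ref{tfin}}\label{pfin}

Put
\[
\sigma=\sqrt{A+4},\qquad c_0=\frac1{128A^2\sigma},\qquad\nu=m^{-1/2}+\bar\beta.
\]
In this proof, $C,C_1,C_2$ depend only on $A$. By (A1), $\|DF(h)^{-1}\|_{op}\le A$ and $\|h-\theta-F(h)\|\le\rho\|h-\theta\|$ on $\Theta$. Hence
\begin{equation}\label{bilip}
\|h-\theta\|/A\le\|F(h)\|\le2\|h-\theta\|,
\end{equation}
and $\wn{\psi(X,h)}\le\sigma$ on $\B(\theta,1)$. Condition \eqref{cond} gives $1\le M\le1/r\le\lambda$, $\beta\le\delta$ and $\delta+Lr\le1$.

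Step $i$ of the pilot multiplies the mean squared error by at most $\rho^2$ and adds at most $Ad\,i^2/m$. As $\rho^L\le n^{-A-1}$,
\[
\E\|\theta_0-\theta\|^2\le n^{-2}+\frac{Ad}m\sum_{i\ge1}\rho^{2(i-1)}i^2\le\frac{Cd}m.
\]
Markov's inequality bounds the probability of $E^c$. Until the last step of the proof, we condition on the pilot data and assume that $E$ holds. We write $F_j$ for $F_j(\theta_0)$. Let $\mathcal T(u)=\sum_{j=0}^KF_j[u,\dots,u]$. Taylor's formula and (A3a) give
\begin{equation}\label{taylor}
\|F(\theta_0+u)-\mathcal T(u)\|\le M^{s-1}\|u\|^s\qquad\text{for }\|u\|\le Lr.
\end{equation}

\subsubsection{Probes and linear systems}

\begin{lem}\label{lprobe}
Let $1\le i\le L$, $1\le j\le K$, let $w_1,\dots,w_j$ be deterministic, and put $W=\prod_l(\lambda\|w_l\|/i)$. Then
\[
\big\|\E Q_{ir}(w_1,\dots,w_j)-F_j[w_1,\dots,w_j]\big\|\le i^s\beta W,\qquad\wn{Q_{ir}(w_1,\dots,w_j)}\le\sigma W.
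\]
\end{lem}

\begin{proof}
By \eqref{kernel}, the scalar factor in the probe has $L^2$ norm at most $W$. The query point lies in $\B(\theta_0,ir)\subset\B(\theta,1)$, which gives the second bound.

For the first, integrate over $X$ and replace $F(\theta_0+\cdot)$ by $\mathcal T$. By \eqref{taylor}, this changes the mean by at most $i^s\beta W$. Now expand $\mathcal T$ in monomials of $U_1,\dots,U_j$. By \eqref{kernel}, only $U_1\cdots U_j$ contributes. Its coefficient is $j!\,(ir/K)^jF_j[w_1/\|w_1\|,\dots,w_j/\|w_j\|]$, so the resulting mean is $F_j[w_1,\dots,w_j]$.
\end{proof}

\begin{lem}\label{lsol}
If $w$ is a random vector independent of the data and the randomness used by $\Sol$, then
\[
\|\Sol(w)\|_2\le2A\|w\|_2,\qquad\wn{\Sol(w)-H_0^{-1}w}\le C_1\lambda\nu\|w\|_2.
\]
\end{lem}

\begin{proof}
By conditioning, we may take $w$ deterministic. Step $i$ reads $x\leftarrow(I_d-H_0)x+w+N_i$. By Lemma \ref{lprobe} and $m_i\ge m/i^2$, the conditional mean of $N_i$ given $x$ has norm at most $\lambda\beta i^{s-1}\|x\|$, and its conditional covariance is at most $(\sigma\lambda\|x\|)^2I_d/m$. Therefore
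\[
\|N_i\|_2\le\lambda\big(\beta L^{s-1}+\sigma\sqrt{d/m}\big)\|x\|_2\le2\sigma\lambda\delta\|x\|_2\le\frac{\|x\|_2}{2A}.
\]
Each step thus multiplies $\|x\|_2$ by at most $1-1/(2A)$ and adds at most $\|w\|$. So $\|x\|_2\le2A\|w\|$ throughout. Next,
\[
\Sol(w)-H_0^{-1}w=-(I_d-H_0)^LH_0^{-1}w+\sum_{i=1}^L(I_d-H_0)^{i-1}N_i.
\]
The weak norm of this vector is at most
\[
\frac{A\|w\|}n+2A\lambda\|w\|\sum_{i=1}^L\rho^{i-1}\left(\beta i^{s-1}+\frac\sigma{\sqrt m}\right)\le C_1\lambda\nu\|w\|.\qedhere
\]
\end{proof}

\subsubsection{The deterministic series}

Set $a_1=2A\sigma\lambda\delta$ and $q=32Aa_1$, so that $q\le1/2$. For $k\ge2$, define
\[
c_k=\sum_{j=2}^k\ \sum_{k_1+\dots+k_j=k}a_{k_1}\cdots a_{k_j},\qquad a_k=4Ac_k.
\]

\begin{lem}\label{lseries}
For all $k\ge1$, $a_k\le2a_1q^{k-1}$. For $k\le K$, $\lambda\|\Delta_k\|\le(M/\lambda)^{k-1}a_k\le a_k$. Moreover,
\[
\Big\|\theta_0+\sum_{k=1}^K\Delta_k-\theta\Big\|\le2A\beta.
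\]
\end{lem}

\begin{proof}
Let $s_k=\sum_{i\le k}a_iq^{-i}$, so that $s_1=1/(32A)$. If $s_{k-1}\le1/(16A)$, then
\[
s_k\le\frac1{32A}+4A\sum_{j\ge2}s_{k-1}^j\le\frac1{32A}+8As_{k-1}^2\le\frac1{16A}.
\]
Hence $a_k\le q^k/(16A)=2a_1q^{k-1}$, and $\sum_ka_k\le1$.

The bound on $\Delta_1$ follows from $\|F(\theta_0)\|\le2\delta$. If it holds for $k_1,\dots,k_j$, with $2\le j\le K$ and $k=\sum_lk_l$, then
\begin{equation}\label{term}
\|F_j[\Delta_{k_1},\dots,\Delta_{k_j}]\|\le\lambda^{-1}(M/\lambda)^{k-1}a_{k_1}\cdots a_{k_j}.
\end{equation}
Summing and applying $H_0^{-1}$ proves the bound on $\Delta_k$ by induction.

Let $\Delta=\sum_{k\le K}\Delta_k$. Then $\|\Delta\|\le1/\lambda\le r$. Expand $\mathcal T(\Delta)$ by multilinearity. By \eqref{series}, the constant term and all the terms with $k_1+\dots+k_j\le K$ cancel. By \eqref{term}, what remains has norm at most
\[
\sum_{k>K}\lambda^{-1}(M/\lambda)^{k-1}c_k\le r(Mr)^K\le\beta,
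\]
since $K\ge s-1$ and $Mr\le1$. So $\|F(\theta_0+\Delta)\|\le2\beta$ by \eqref{taylor}, and \eqref{bilip} concludes.
\end{proof}

\subsubsection{The random corrections}

Independence enters through the next lemma. It bounds a weak norm by weak norms of the errors, with no factor $\sqrt d$.

\begin{lem}\label{lmulti}
Let $T$ be a deterministic $j$-linear map. Let $V_1,\dots,V_j$ be independent random vectors and $v_1,\dots,v_j$ deterministic ones, with $\max\{\|V_l\|_2,\|v_l\|\}\le b_l$. Then
\[
\wn{T[V_1,\dots,V_j]-T[v_1,\dots,v_j]}\le\|T\|_{op}\sum_{i=1}^j\wn{V_i-v_i}\prod_{l\ne i}b_l.
\]
\end{lem}

\begin{proof}
The difference is the sum over $i$ of $T[V_1,\dots,V_{i-1},V_i-v_i,v_{i+1},\dots,v_j]$. The inner product of the $i$-th term with a fixed unit vector equals $\ip{Y_i}{V_i-v_i}$, where $Y_i$ is a function of $V_1,\dots,V_{i-1}$. By independence, $\|Y_i\|_2\le\|T\|_{op}\prod_{l\ne i}b_l$. Conditioning on $Y_i$ gives $\E\ip{Y_i}{V_i-v_i}^2\le\|Y_i\|_2^2\wn{V_i-v_i}^2$.
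\end{proof}

\begin{lem}\label{lcorr}
Let $C_2=\sigma(A+2C_1)$ and $\eta=C_2\nu/a_1$. For every interval $I$ of length $k$,
\[
\lambda\|\hat\Delta_I\|_2\le a_k,\qquad\wn{\hat\Delta_I-\Delta_k}\le(2k-1)\,\eta\,a_k.
\]
\end{lem}

\begin{proof}
For $k=1$, we have $\|\hat R_I\|_2^2\le4\delta^2+Ad/m\le\sigma^2\delta^2$ and $\wn{\hat R_I-R_1}\le\sigma\nu$. Lemma \ref{lsol} gives $\lambda\|\hat\Delta_I\|_2\le a_1$ and
\[
\wn{\hat\Delta_I-\Delta_1}\le A\sigma\nu+C_1\lambda\nu\sigma\delta\le C_2\nu=\eta a_1.
\]

Let $k\ge2$, and assume the claim for shorter intervals. For each partition $\pi=(I_1,\dots,I_j)$, the vectors $\hat\Delta_{I_1},\dots,\hat\Delta_{I_j}$ are independent. Hence $\|W_\pi\|_2\le\prod_la_{|I_l|}$ and $\|W_I\|_2\le c_k$. Define
\[
\tilde R_I=\sum_\pi F_j[\hat\Delta_{I_1},\dots,\hat\Delta_{I_j}].
\]
Since $\|F_j\|_{op}\le\lambda^{j-1}$, we have $\|\tilde R_I\|\le W_I/\lambda$.

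Condition on the shorter intervals. By Lemma \ref{lprobe}, one repetition in step 2 has mean within $\beta W_I$ of $\tilde R_I$. Its second moment in any direction is at most $\sum_\pi(W_I/W_\pi)\sigma^2W_\pi^2=\sigma^2W_I^2$, the sum being over $W_\pi>0$. Averaging $m$ repetitions and removing the conditioning, we get
\[
\wn{\hat R_I-\tilde R_I}\le\sigma\nu c_k,\qquad\|\hat R_I\|_2\le\left(\frac1\lambda+\beta+\sigma\sqrt{\frac dm}\right)c_k\le\frac{2c_k}\lambda.
\]
Lemma \ref{lsol} now gives $\lambda\|\hat\Delta_I\|_2\le4Ac_k=a_k$.

Apply Lemma \ref{lmulti} to each partition, with $b_l=a_{|I_l|}/\lambda$. Since $\sum_l(2|I_l|-1)\le2k-2$,
\[
\wn{\tilde R_I-R_k}\le(2k-2)\,\eta\,c_k.
\]
Together with Lemma \ref{lsol} and $\eta\ge C_2\nu$, this yields
\[
\wn{\hat\Delta_I-\Delta_k}\le2C_1\nu c_k+A\sigma\nu c_k+A(2k-2)\eta c_k\le(2k-1)\,\eta\,a_k.\qedhere
\]
\end{proof}

\subsubsection{End of the proof}

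Let $N$ be the number of observations in $\hat F$, so that $N\ge n-10K^2m\ge n/2$. Let $\tilde\psi$ be the average of $\psi(X,\theta)$ over these observations. Since $\Delta_1=-H_0^{-1}F(\theta_0)$,
\begin{align*}
\hat\theta_n-\theta+H^{-1}\tilde\psi={}&\Big(\theta_0+\sum_{k=1}^K\Delta_k-\theta\Big)+\sum_{k=2}^K\big(\hat\Delta_{\{1,\dots,k\}}-\Delta_k\big)-\big(\Sol(\hat F)-H_0^{-1}\hat F\big)\\
&-H_0^{-1}\big(\hat F-F(\theta_0)-\tilde\psi\big)-\big(H_0^{-1}-H^{-1}\big)\tilde\psi.
\end{align*}
We bound the weak norms of the five terms in turn.
\begin{itemize}
\item The first is at most $2A\bar\beta$, by Lemma \ref{lseries}.
\item The second is at most $2C_2\nu\sum_{k\ge2}(2k-1)q^{k-1}\le C\lambda\delta\nu$, by Lemmas \ref{lseries} and \ref{lcorr}.
\item The third is at most $C_1\sigma\lambda\delta\nu$, by Lemma \ref{lsol} and $\|\hat F\|_2\le\sigma\delta$.
\item The fourth is at most $A^2\sqrt{\delta/N}$, by (A2).
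\item The fifth is at most $A^{5/2}\|H_0-H\|_{op}/\sqrt N$, and (A3a) gives $\|H_0-H\|_{op}\le2(M\delta)^{\min\{1,s-1\}}$.
\end{itemize}
Note that $\lambda\delta\nu\le\lambda\delta/\sqrt m+\bar\beta$. These bounds are uniform on $E$, so we may remove the conditioning. Finally, without conditioning,
\[
\wn{\tilde\psi-\bar\psi_n}^2\le A\left(\frac1N-\frac1n\right)\le\frac{20AK^2m}{n^2}.
\]
The theorem follows. \qed

\subsection{Proof of Theorem \ref{teff} and Corollary \ref{cci}}\label{peff}

In both cases $t\to\infty$. We apply Theorem \ref{tfin} with $\delta=t\sqrt{d/m}$, so that $\PP(E^c)\le C/t^2$. Also $K\sqrt{m/n}\to0$, and $m\ge L$ for large $n$. It remains to check the other parts of \eqref{cond} and to show that the other error terms vanish.

\medskip\noindent\textbf{Case (i).} Here $r=t^2\delta$ and $\delta\le t^2\sqrt{d/n}$. For large $n$, $d/n\le n^{-1/s}$, while $t$ and $L$ are $O(\log n)$. Thus $\delta$ and $MrL$ tend to zero at a polynomial rate, and
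\[
\beta L^{s-1}/\delta=t^2(MrL)^{s-1}\to0.
\]
Next, $\lambda\delta=2K^{5/2}/t^2$ and $\sqrt{n/m}\le t$, so $\lambda\delta\sqrt{n/m}\to0$. Since $s$ is fixed, $\bar\beta=O(r^s)$, and
\[
\sqrt n\,r^s\le t^{4s}\big(d/n^{1-1/s}\big)^{s/2}\le t^{-4s}\to0.
\]

\medskip\noindent\textbf{Case (ii).} Assumption (A3a) holds with $s=K+1$ and $M=2A(K+1)^\alpha$, and $MrL=1/3$. Hence
\[
\beta L^{s-1}=r\,3^{-K}\le1/n\le\delta,\qquad\bar\beta\le A/n.
\]
Moreover $\lambda=O(\log^{\alpha+7/2}n)$, $\delta\le t^2K\sqrt{d/n}$ and $\sqrt{n/m}\le Kt$. Therefore
\[
\lambda\delta\sqrt{n/m}=O\Big(t^3\sqrt{d/n}\,\log^{\alpha+11/2}n\Big)=O(1/t).
\]
In particular $\delta\le M\delta\le\lambda\delta\to0$.

In both cases, Chebyshev's inequality gives \eqref{eff}. \qed

\medskip\noindent\textbf{Proof of Corollary \ref{cci}.} The variable $\ip{H^{-1}v}{\psi(X,\theta)}$ has a bounded third moment, and its variance $s_v^2$ is bounded below. So the normal limit follows from \eqref{eff} and Lyapunov's theorem.

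Now condition on the pilot, on $E$. Lemma \ref{lsol} gives
\[
\|\hat w-H^{-1}v\|_2\le C_1\sqrt d\,\lambda\nu+A^2\|H_0-H\|_{op}.
\]
This tends to zero because $\sqrt d\,\lambda\nu\le\lambda\delta(1+\sqrt n\,\bar\beta)$. For a new observation $X$, the $L^2$ distance between $\ip{\hat w}{\psi(X,\theta_0)}$ and $\ip{H^{-1}v}{\psi(X,\theta)}$ is at most $\sigma\|\hat w-H^{-1}v\|_2+A^2\sqrt\delta$, which also tends to zero. Replacing the first variable by the second thus changes $\hat s_v$ by $o_\PP(1)$. The law of large numbers for uniformly integrable arrays concludes. \qed

\subsection{Proof of Theorem \ref{tlow} and Corollary \ref{ciff}}\label{plow}

We use two classical facts. First, the norm of a symmetric multilinear form on a Euclidean space is the supremum of its absolute value on the unit diagonal \cite{Ban}. Second, for every $\gamma>0$ there is a smooth $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1,\infty)$, with $|\chi^{(j)}|/j!\le(Cj^\gamma)^j$ for $j\ge1$. It is obtained by integrating the bump function of \cite[Theorem 1.3.5]{Hor}. Take $\gamma=1$ in the H\"older case and $\gamma=\alpha-a$ in the Gevrey case.

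\medskip\noindent\textbf{The bump.} Let $\phi(y)=y_1\chi(\|y\|^2)$, which vanishes outside the unit ball. For $\|y\|\le1$ and $\|u\|=1$, the $k$-th Taylor coefficient at zero of $t\mapsto\chi(\|y\|^2+2t\ip yu+t^2)$ is at most $\sum_{i\le k}3^i\sup|\chi^{(i)}|/i!$ in absolute value. By the first fact, for a constant $C'\ge1$ independent of $d$,
\[
\|D^j\nabla\phi\|_{op}/j!\le b_j:=(C'j^\gamma)^j\qquad(j\ge1).
\]

\medskip\noindent\textbf{The problems.} Put $\delta=\sqrt x/4$. Let $z_1,\dots,z_N$ be a maximal $2\delta$-separated subset of $\B(0,4\delta)\cap e_1^\perp$. Comparing volumes gives $N\ge2^{d-1}$. For signs $\zeta_i$ chosen below, let
\[
g(X,h)=\frac14\|h\|^2-\ip Xh+\varepsilon\delta\sum_{i=1}^N\zeta_i\,\phi\left(\frac{h-z_i}\delta\right).
\]
The $i$-th law is $X\sim\mathcal N(z_i/2,I_d)$. We take $\Theta=\R^d$ and $h_{\rm init}=0$.

The supports of the bumps have disjoint interiors, so their contribution to $F_j$ has norm at most $\varepsilon b_j\delta^{-j}$. Suppose that
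\begin{equation}\label{small}
\varepsilon b_1/\delta\le1/4.
\end{equation}
Then $I_d/4\preceq\nabla^2g\preceq3I_d/4$. On $\B(z_i,\delta/2)$ the perturbation equals $\varepsilon\zeta_ih_1$, so under the $i$-th law
\[
\theta=z_i-2\varepsilon\zeta_ie_1,\qquad\ip{e_1}\theta=-2\varepsilon\zeta_i,\qquad H=I_d/2.
\]
Assumptions (A1) and (A2) follow.

\medskip\noindent\textbf{Verifying (A3a).} Take $\varepsilon=c'\delta^s$. Then $\varepsilon b_j\delta^{-j}\le c'b_j$ for $j\le K$, and
\[
\|F_K(h)-F_K(h')\|_{op}\le C_s\,\varepsilon\delta^{-K}\min\{1,\|h-h'\|/\delta\}\le C_sc'\|h-h'\|^{s-K}.
\]
For small $c'$, both \eqref{small} and (A3a) hold, even with $M=1$.

\medskip\noindent\textbf{Verifying (A3b).} Both \eqref{small} and (A3b) hold if $\varepsilon b_j\delta^{-j}\le j^{\alpha(j-1)}/4$ for all $j\ge1$. With $C''=2^\alpha C'$, it is enough that $4\varepsilon\le(\delta j^a/C'')^j$ for all $j$. The minimum of the right side over real $j>0$ is $\exp(-(a/e)(C''/\delta)^{1/a})$, which gives the stated $\varepsilon$.

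\medskip\noindent\textbf{Choosing the signs.} Let $P_0$ be the law of $n$ standard Gaussian vectors, and $\Lambda_i$ the density with respect to $P_0$ of the sample under the $i$-th law. For independent uniform signs,
\[
\E_\zeta\Big\|\frac1N\sum_i\zeta_i\Lambda_i\Big\|_{L^2(P_0)}^2=\frac1{N^2}\sum_ie^{n\|z_i\|^2/4}\le\frac{e^{d/4}}{2^{d-1}}\le\frac14,
\]
since $d\ge5$. Fix signs for which this norm is at most $1/2$. If $i$ is uniform, any guess $\hat\zeta\in\{-1,1\}$ based on the sample satisfies
\[
\PP(\hat\zeta=\zeta_i)=\frac12+\frac12\,\E_{P_0}\Big[\hat\zeta\,\frac1N\sum_l\zeta_l\Lambda_l\Big]\le\frac34.
\]
When $|T-\ip{e_1}\theta|<\varepsilon$, the sign of $-T$ equals $\zeta_i$. This proves the theorem. \qed

\medskip\noindent\textbf{Proof of Corollary \ref{ciff}.} Sufficiency is Theorem \ref{teff}(i). In the family above, $\ip{e_1}{H^{-1}\bar\psi_n}=-2\ip{e_1}{\bar X}$ is a statistic. So an efficient estimator would give $T=\ip{e_1}{\hat\theta_n-2\bar X}$ with error $o_\PP(n^{-1/2})$, uniformly over the family. If $d$ is not $o(n^{1-1/s})$, then along a subsequence $d\to\infty$ and $\sqrt n\,\varepsilon$ is bounded below. This contradicts Theorem \ref{tlow}.

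For the Gevrey class, apply Theorem \ref{tlow} with some $a'\in(a,\alpha)$. It gives $\varepsilon\ge c\exp(-C\log^{a/a'}n)=n^{-o(1)}$. \qed

\subsection{Proof of Theorem \ref{tapp}}\label{papp}

Here constants depend only on $B$, $J$ and $f_0$. For an isotropic sub-Gaussian vector in $\R^p$, the empirical second moment matrix of $n_0$ copies is within $C(\sqrt{p/n_0}+p/n_0)$ of $I_p$ in expected operator norm \cite[Theorem 4.7.1]{Ver}. We apply this to $S^{-1/2}Z$, multiplied by a random sign to center it, with $n_0=\lceil\sqrt{np}\rceil$. So $S/2\preceq\hat S\preceq2S$ with probability tending to one.

Condition on such an $\hat S$, and work in the new coordinates. There $I_p/4\preceq\E[ZZ^T]\preceq I_p$ and $\|\theta\|\le2B$, so $\B(\theta,1)\subset\Theta$. For a parameter $u$, let $Z_u=(\ip{u_k}Z)_{k\le J}$ be its linear predictor, with $J=1$ outside the softmax case. By \eqref{design} and Minkowski's inequality,
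\begin{equation}\label{mom}
\|u\|^2/4\le\E\|Z_u\|^2\le\|u\|^2,\qquad\left(\E\|Z_u\|^k\right)^{1/k}\le B\sqrt k\,\|u\|\quad(k\ge2).
\end{equation}
In the softmax case we write $\Phi(y)=\log(1+\sum_ke^{y_k})$.

\medskip\noindent\textbf{Verifying (A1).} We have $u^T\nabla^2G(h)u=\E[Z_u^TV_hZ_u]$, where $V_h$ is $1$, $\nabla^2\Phi(Z_h)$ or $f(Z_{h-\theta}\mid Z)$ in the three models. In all cases $0\preceq V_h\preceq BI_J$. On the event $\Omega=\{\|Z_h\|+\|Z_\theta\|\le R\}$, we also have $V_h\succeq c_RI_J$ for some $c_R>0$. For $h\in\Theta$ and $\|u\|=1$, \eqref{mom} gives $\PP(\Omega^c)\le C/R^2$, and so $\E[\|Z_u\|^2\mathbf 1_{\Omega^c}]\le C/R$ by the Cauchy--Schwarz inequality. For a large constant $R$, it follows that
\[
(c_R/8)I_d\preceq\nabla^2G\preceq BI_d\qquad\text{on }\Theta.
\]
Thus $g/B$ satisfies (A1).

\medskip\noindent\textbf{Verifying (A2).} Let $\|v\|=1$. For least squares, $|\ip v{\psi(X,h)}|=|Y-Z_h|\,|Z_v|$. In the other models it is at most $\sqrt2\|Z_v\|$. By H\"older's inequality and \eqref{mom}, its third moment is bounded on $\Theta$, and so is its variance.

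For the smooth losses, $|\ip v{\psi(X,h)-\psi(X,\theta)}|\le\|Z_v\|\|Z_{h-\theta}\|$, whose $L^2$ norm is at most $C\|h-\theta\|$. For quantile regression, the second moment of this difference is at most $B\,\E[Z_v^2|Z_{h-\theta}|]\le C\|h-\theta\|$.

\medskip\noindent\textbf{Verifying (A3b).} For least squares, $F_j=0$ when $j\ge2$. For softmax, if $|\mathrm{Im}\,y_k|\le\pi/4$ for all $k$, then
\[
\mathrm{Re}\Big(1+\sum_ke^{y_k}\Big)\ge\frac1{\sqrt2}\Big(1+\sum_ke^{\mathrm{Re}\,y_k}\Big).
\]
So $\nabla\Phi$ is analytic on this strip, with norm at most $\sqrt2$. Cauchy's estimate gives $\|D^j\nabla\Phi(y)[w,\dots,w]\|/j!\le\sqrt2\,(4\|w\|/\pi)^j$ for real $y$ and $w$. For quantile regression, the corresponding bound is the assumption on $f$. In both cases we may differentiate under the expectation. For unit vectors $u,v$ and $j\ge2$, this gives
\[
|\ip v{F_j(h)[u,\dots,u]}|\le C^j\,\E\big[\|Z_v\|\|Z_u\|^j\big]\le C^j\big(B\sqrt{j+1}\big)^{j+1}\le\big(A\sqrt j\big)^{j-1},
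\]
if $A$ is large. The form $D^{j+1}G$ is symmetric, so by \cite{Ban} the same bound holds for $\|F_j\|_{op}$. This is (A3b) with $\alpha=1/2$.

\medskip\noindent\textbf{Conclusion.} Theorem \ref{teff}(ii) applies conditionally on $\hat S$, uniformly in $\hat S$. The expansion \eqref{eff} is unchanged by rescaling the loss and is equivariant under the change of coordinates. The direction $v$ becomes $(2\hat S)^{-1/2}v$, whose norm lies in $[1/2,1]$. Omitting the first $n_0=o(n)$ observations changes $\ip v{H^{-1}\bar\psi_n}$ by $o_\PP(n^{-1/2})$. This proves the first claim.

The second claim follows from the third-moment bound and Lyapunov's theorem. In well-specified logistic and softmax models $\Sigma=H$, and the verification of (A1) shows that $H\succeq cS$. \qed

\end{document}
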